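# Smooth soliton collapse along spacelike submanifolds at arbitrary rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the focusing quintic wave equation in $\mathbb R^{1+d}$, $d\ge3$, that become singular along a prescribed closed acausal spacelike submanifold $S$ of codimension four. No symmetry is assumed. The singularity is formed by three-dimensional ground states, spread along timelike submanifolds, whose width shrinks to zero at $S$. If $S$ has a spacelike unit normal field, the rate can be $t^{\nu(\sigma)}$ for any smooth function $\nu:S\to(1,\infty)$. A single smooth solution therefore exhibits a whole interval of rates. For $d\ge4$ the linearised equation has an unbounded number of unstable modes. We invert it by a Carleman estimate that uses no spectral information about the soliton.

## 1. Introduction

This paper concerns singularity formation for
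$$P[\phi]:=\Box\phi+\phi^5=0\tag{1.1}$$
on Minkowski space $(\mathbb R^{1+d},\eta)$, with coordinates $y=(y^0,\bar y)$ and $\Box=-\partial_{y^0}^2+\Delta$. The equation is energy critical for $d=3$ and supercritical for $d\ge4$. For $q\neq0$, the ground state
$$W_q(x)=q\,(|x|^2+q^4/3)^{-1/2},\qquad x\in\mathbb R^3,\qquad W:=W_1,$$
solves $\Delta W_q+W_q^5=0$. It has width $q^2$ and tail $q/|x|$. In higher dimensions it describes a flat soliton sheet of codimension three.

Kadar [Kad26] showed that for $d=3$ several ground states can collapse at a point, from smooth data, with width $t^\nu$ for any $\nu>8$. We show that both the singular set and the rate along it can be prescribed. As in [Kad26], our solutions live to the future of the singularity, which forms when time is reversed. Here is a first version of the main theorem.

**Theorem 1.1.** *Let $d\ge3$ and let $S\subset\mathbb R^{1+d}$ be a closed, spacelike, acausal submanifold of codimension four.*

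*(a) Suppose that $S$ has a spacelike unit normal field, which is automatic for $d\le5$. Let $\nu:S\to(1,\infty)$ be any smooth function. There is a $C^\infty$ solution of (1.1), defined near $S$ in its causal future with $S$ removed and smooth across the light cone of $S$, which consists to leading order of four ground state sheets meeting at $S$. At proper time $t$ from $\sigma\in S$, their widths are asymptotic to positive multiples of $t^{\nu(\sigma)}$.*

*(b) For every $S$ and every constant $\nu\in\{2,4,6,\dots\}$, the same holds with a single sheet, whose velocity field along $S$ can be prescribed.*

For the Cauchy problem this has two consequences. Write $E(W)=\frac13\int_{\mathbb R^3}|\nabla W|^2$.

**Corollary 1.2 (Singular sets).** *Let $d\ge4$, let $S_0\subset\mathbb R^d$ be a closed submanifold of codimension three, and let $K\subset S_0$ be compact and nonempty. For some $s_0>0$ there is a solution of (1.1) that is smooth on $([0,s_0]\times\mathbb R^d)\setminus(\{0\}\times K)$, compactly supported in space, bounded in $\dot H^1\times L^2$, and unbounded near every point of $\{0\}\times K$. If $K=S_0$, its energy density converges weakly, as $y^0\downarrow0$, to an integrable function plus $E(W)\,\mathcal H^{d-3}|_{S_0}$.*

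**Corollary 1.3 (Rates).** *Let $d\ge4$ and $\alpha>1/2$. Let $L:[1,\infty)\to[0,\infty)$ be nondecreasing, with $L(s)/s$ nonincreasing and tending to $0$. There is a smooth, spatially compactly supported solution on some $(0,s_0]\times\mathbb R^d$, bounded in $\dot H^1\times L^2$, with*
$$\|\phi(s)\|_{L^\infty}\asymp s^{-\alpha}e^{L(|\log s|)}\qquad\text{as }s\downarrow0 .$$

The self-similar rate is $s^{-1/2}$, so these singularities are of type II.

*Overview of the introduction.* Section 1.1 discusses earlier work. Section 1.2 introduces the geometry needed for the precise theorem, which is stated in Section 1.3. Section 1.4 describes the proof.

### 1.1 Singularity formation: points versus submanifolds

**Concentration at points.** For $d=3$, Krieger, Schlag and Tataru [KST09] and Krieger and Schlag [KS14] constructed radial solutions with width $t^\nu$, $\nu>1$. Oscillating rates were obtained in [DHKS14]. These solutions have limited regularity across the light cone. Constructions in other critical dimensions include [HR12, Jen17], and Collot [Col18] obtained smooth radial solutions with quantised rates for supercritical equations in high dimensions.

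The work closest to ours is [Kad26]. Recent nonradial constructions include collapsing solitons in four dimensions [4D26], concentric bubbles built from excited states [CHS26], and critical wave maps into general targets [Colb26]. In all of these the solitons concentrate at points.

**Singular sets of positive dimension.** For singularities of ODE type, spacelike blow-up hypersurfaces and compact blow-up sets can be prescribed [KL93, CMZ18, CMZ19, KL26]. Theorem 1.1 and Corollary 1.2 are counterparts of these results for soliton concentration.

Concentration along a flat subspace at a constant rate is obtained trivially from $d=3$, by adding variables on which the solution does not depend. For heat equations, bubbling along circles and spheres has been constructed by symmetry reduction [DMW17, DMWZ26], and a construction without symmetry is conjectured in [DMW17]. Stable solitons of fixed width can follow timelike minimal submanifolds [Jer09, DJM18]. We know of no earlier construction of soliton collapse along a general submanifold for a wave equation.

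The obstacle is the negative eigenvalue $-\lambda_0^2$ of $-\Delta-5W^4$. At frequency $\xi$ along the sheet, the corresponding amplitude approximately solves
$$\ddot a=(\lambda_0^2q^{-4}-|\xi|^2)\,a .$$
As $q\to0$, more and more modes become unstable, each passing through a turning point. The usual treatment of finitely many unstable directions separated by a spectral gap is therefore unavailable. In elliptic problems the same effect produces resonances and forces one to exclude parameter values [DMP10].

### 1.2 Geometric setup

The normal bundle $NS$ has fibres isometric to $\mathbb R^{1+3}$. Let $\Box_0$ be the wave operator of the fibres. For a future unit timelike section $z$ and $X\in N_\sigma S$, set
$$t_z=-\eta(X,z),\qquad x_z=X-t_zz\in z^\perp,\qquad r_z=|x_z| .$$
Let $e$ be the normalised projection of $\partial_{y^0}$ to $NS$, and put
$$\rho=(t_e^2+r_e^2)^{1/2},\qquad \Gamma_\kappa=\{t_e>-\kappa r_e\}\subset NS\qquad(0<\kappa<1).$$
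The cone $\Gamma_\kappa$ contains every nonzero normal vector with $X^0\ge0$.

Fix smooth future unit timelike sections $z_1,\dots,z_J$, distinct at every point. Abbreviate $t_j=t_{z_j}$, and similarly $x_j,r_j$. We call $\{r_j=0,\ t_j>0\}$ the $j$-th *ray*. Define $d_{jk}>0$ by $\cosh d_{jk}=-\eta(z_j,z_k)$ for $j\ne k$.

A *sheet* with velocity $z_j$ is a smooth timelike submanifold $\Sigma_j$ with boundary $S$ and inward unit conormal $z_j$, whose mean curvature vanishes to infinite order at $S$. Sheets always exist. Indeed, write $\Sigma_j$ as a normal graph over $\{\sigma+tz_j(\sigma)\}$. Since $S$ is noncharacteristic for the minimal surface system, zero Cauchy data determine a formal solution in powers of $t$, and Borel's lemma applies.

Let $F_j(t,\sigma)$ be the geodesic of $\Sigma_j$ with initial velocity $z_j(\sigma)$, and let $\Pi_j(t,\sigma)$ be parallel transport along it in the normal bundle of $\Sigma_j$. *Fermi coordinates* are given by
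$$(t,x,\sigma)\mapsto F_j(t,\sigma)+\Pi_j(t,\sigma)x,\qquad x\in z_j^\perp\subset N_\sigma S.\tag{1.2}$$

### 1.3 Main result

For functions $p_j(t,\sigma)$ define the delay operator
$$(\mathfrak Mp)_j(t)=t\,\dot p_j(t)+\sum_{k\ne j}\frac{p_k(e^{d_{jk}}t)}{\sinh d_{jk}} .$$

**Definition 1.4.** Let $\nu:S\to(1,\infty)$ be smooth and $\mu=\nu/2$. Smooth functions $p_j$ on $(0,\infty)\times S$ are *admissible* if the following hold.

1. Each $t^{-\mu}p_j$ is bounded away from zero, and is bounded together with all its derivatives under $t\partial_t$ and $\partial_\sigma$.
2. For each $j$, $\inf 2t\dot p_j/p_j>1$.
3. For each $j$, $(\mathfrak Mp)_j(t)+t\,\phi_{\rm rad}(tz_j)=0$. Here either $\phi_{\rm rad}=0$, or $\mu$ is a constant integer and $\phi_{\rm rad}\in C^\infty(NS)$ is on each fibre a homogeneous polynomial of degree $\mu-1$ with $\Box_0\phi_{\rm rad}=0$.

For pure powers, condition 3 is the balancing condition of [Kad26], imposed at each point of $S$.

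**Theorem 1.5.** *Let $S$ be as in Theorem 1.1, let $\Sigma_j$ be sheets with velocities $z_j$, let $p_j$ be admissible, and let $\kappa\in(0,1)$. For some $\epsilon_1>0$ there is a $C^\infty$ solution $\phi$ of (1.1) on*
$$\{\sigma+X:\ X\in\Gamma_\kappa,\ \rho<\epsilon_1\}$$
*with the following behaviour. For some $c>0$, in the region $|x|\le ct$ of the Fermi coordinates of $\Sigma_j$,*
$$\phi=W_{q_j(t,\sigma)}\big(x-\zeta_j(t,\sigma)\big)+\psi_j,$$
*where $q_j/p_j\to1$ uniformly as $t\to0$, and*
$$|\zeta_j|\lesssim t^\nu,\qquad|\psi_j|\lesssim t^{\mu-2}(|x|+t^\nu),\qquad|\partial\psi_j|\lesssim t^{\mu-2}.$$
*Outside these regions, $|\phi|+\rho|\partial\phi|\lesssim\rho^{\mu-1}$.*

Theorem 1.1 follows from Theorem 1.5 and the examples in Lemma 5.1.

**Remark 1.6 (The critical dimension).** For $d=3$ and pure powers, Theorem 1.5 recovers the smooth existence result of [Kad26], without relying on it. Lemma 5.1 then gives every $\nu>1$, and also smooth solutions whose width is not asymptotic to a multiple of any power of $t$.

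**Remark 1.7 (Scope).** We do not address stability, or the necessity of the admissibility condition.

### 1.4 Ideas of the proof

*Approximate solution.* Following [KST09, Kad26], we alternate between an elliptic problem at the scale of the solitons and a wave equation at the self-similar scale. Derivatives along $S$ are of lower order in both. At the self-similar scale a sheet looks like the wave $p_j(t_j+r_j)/r_j$, which is smooth across the future light cone. Matching with the soliton requires the total field to have no constant term on any ray, and $\mathfrak M$ computes that term. The iteration gives an ansatz $\phi_A$ whose error vanishes to infinite order at $S$.

*Linear estimate.* We do not separate stable from unstable modes. Consider the flat model with potential $V=t^{-2\nu}\mathcal V(x/t^\nu)$. Conjugating $\Box+V$ by $t^N$ gives, up to a smaller term, $\Box+V-N^2t^{-2}+2Nt^{-1}\partial_t$. With $Y=t\partial_t+\nu x\cdot\nabla_x$,
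$$\int\Big(\Box+V-\frac{N^2}{t^2}\Big)v\,\Big(Yv+\frac{1+\nu}2v\Big)=\int\nu|\partial_\sigma v|^2+(\nu-1)\Big(\frac{N^2}{t^2}v^2-|\partial_tv|^2\Big).$$
The potential and the transversal gradient have disappeared, whatever $\mathcal V$ is. The tangential derivatives have a good sign. So does the term in $v^2$, precisely because $\nu>1$. The last term is dominated by the contribution of $2Nt^{-1}\partial_t$.

This leads to a Carleman estimate, and then to a right inverse by duality, as in the theory of local solvability [Hör63]. Multipliers that follow the scale of a soliton appear in the energy–virial functionals of [RS11, Jen17].

**Overview.** Section 2 sets up function spaces and coordinates. Section 3 identifies the model operators and Section 4 inverts them. Section 5 constructs $\phi_A$. Section 6 proves the linear estimate, and Section 7 completes the proofs.

## 2. Geometric and analytic setup

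Fix the data of Theorem 1.5 and put $\delta=\min\{1,\min_S\nu-1\}$. Up to the end of Section 5 we work in $\Gamma=\Gamma_\kappa$, for small $\rho$.

### 2.1 Conormal functions

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\mathcal D_j(\theta)=\{r_j<\theta t_j\}$, and fix $\theta_0<1/8$ such that the cones $\mathcal D_j(5\theta_0)$ are disjoint. Set $\chi_j=\chi(r_j/(\theta_0t_j))$, extended by zero to $t_j\le0$, and
$$\ell=\rho^\nu,\qquad R=\sum_j\chi_j\,(r_j^2+t_j^{2\nu})^{1/2}+\Big(1-\sum_j\chi_j\Big)\rho,\qquad w=\frac{\rho^{\mu-2}}R .$$
Thus $\ell$ is the width of the solitons, $R$ is a regularised distance to the rays, and $w$ is the size of $\partial_t^2W_{p_j}$. We have
$$\ell\lesssim R\lesssim\rho,\qquad\ell\lesssim\rho^{1+\delta}.$$
The *cores* are the sets $\{t_j>0,\ r_j\le2t_j^\nu\}$, where $R\asymp\ell$. The cutoff $\vartheta=1-\sum_j\chi_j\,\chi(r_j/t_j^\nu)$ equals $1$ outside them.

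We use finitely many charts on $S$, with orthonormal frames of $z_j^\perp$ and $e^\perp$. The coordinates $(t,x,\sigma)$ mean $(t_j,x_j,\sigma)$ in $\mathcal D_j(4\theta_0)$ and $(t_e,x_e,\sigma)$ outside $\bigcup_j\mathcal D_j(\theta_0)$.

**Definition 2.1.** Let $\mathsf w$ be a product of powers of $\rho,\ell,R$. We write $f\in\mathcal O(\mathsf w)$ if $f$ is smooth and
$$|\partial_t^k\partial_x^\alpha\partial_\sigma^\gamma f|\le C_{k,\alpha,\gamma,\epsilon}\;\rho^{-\epsilon}\rho^{-k}R^{-|\alpha|}\,\mathsf w$$
for all $k,\alpha,\gamma$ and all $\epsilon>0$. The bound is *sharp* if one may take $\epsilon=0$ whenever $\gamma=0$. We use the same notation for functions of $(t,\sigma)$, with $t$ in place of $\rho$.

The factor $\rho^{-\epsilon}$ absorbs the logarithms produced by differentiating $\nu$. Let $\mathrm{Diff}^2$ denote the operators of order at most two in $\rho\partial_t$, $R\partial_x$, $\partial_\sigma$ with coefficients in $\mathcal O(1)$. They preserve each class $\mathcal O(\mathsf w)$. These notions do not depend on the frames.

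### 2.2 Coordinates adapted to the sheets

Regard (1.2) as a smooth map $\Phi_j$ on $NS$, so that $\Phi_j(X)=\sigma+X+O(\rho^2)$. Let the indices $m,n$ run over the coordinates $(\xi^m)=(t,\sigma)$. Then
$$\Phi_j^*\eta=h_{mn}\,d\xi^md\xi^n+|dx+A_mx\,d\xi^m|^2 .$$
The matrices $A_m(t,\sigma)$ are antisymmetric and $A_t=0$. The coefficients $h_{mn}(t,x,\sigma)$ are smooth, and
$$h^{tt}+1,\ h^{t\sigma}=O(|x|),\qquad\nabla_x\log\sqrt{|\det h|}=-H_j+O(|x|),\tag{2.1}$$
where $H_j=O(t^\infty)$ is the mean curvature vector of $\Sigma_j$.

Given displacements $\zeta_j(t,\sigma)\in z_j^\perp$ with $\zeta_j\in\mathcal O(t^\nu)$, define
$$\Phi_\zeta(X)=\sigma+X+\sum_j\chi_j(X)\big[\Phi_j(X+\zeta_j(t_j,\sigma))-\sigma-X\big].$$
The sum is $O(\rho^{1+\delta-\epsilon})$ with all derivatives under $\rho\partial_X$ and $\partial_\sigma$. Hence $\Phi_\zeta$ is a $C^1$ diffeomorphism from a neighbourhood of the zero section onto a neighbourhood of $S$. It is smooth off the zero section, and all its derivatives and those of its inverse are bounded by powers of $1/\rho$.

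Let $g=\Phi_\zeta^*\eta$, with wave operator $\Box_\zeta$, and let $h_S$ be the metric of $S$. Then
$$g=-dt^2+dx^2+h_S+O(\rho^{\delta-\epsilon}),\quad\text{with all derivatives under }\rho\partial_X,\ \partial_\sigma .\tag{2.2}$$
In $\mathcal D_j(\theta_0)$, with $h$ evaluated at $x+\zeta_j$, we have exactly
$$g^{-1}=\sum_i\partial_{x^i}\otimes\partial_{x^i}+h^{mn}D_m\otimes D_n,\qquad D_m=\partial_m-b_m\cdot\nabla_x,\qquad b_m=\partial_m\zeta_j+A_m(x+\zeta_j).\tag{2.3}$$

## 3. Mapping properties and model operators

In the coordinates of the $j$-th ray, put
$$B_{\zeta_j}=\ddot\zeta_j\cdot\nabla_x+2\dot\zeta_j\cdot\nabla_x\partial_t-(\dot\zeta_j\cdot\nabla_x)^2\ \in\ \frac{\ell}{R\rho^2}\,\mathrm{Diff}^2 .$$

**Lemma 3.1.** *The operator $\Box_\zeta-\Box_0-\sum_j\chi_jB_{\zeta_j}$ belongs to $\rho^{\delta-2}\mathrm{Diff}^2$. If $\zeta$ changes by $\mathcal O(t^{\nu+a})$, $a\ge0$, this operator changes by an element of $\rho^{a+\delta-2}\mathrm{Diff}^2$.*

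*Proof.* Where $R\asymp\rho$, the first claim follows from (2.2). In $\mathcal D_j(\theta_0)$, (2.3) gives
$$\Box_\zeta=\Delta_x+\nabla_x\log\sqrt{|\det h|}\cdot\nabla_x+|\det h|^{-1/2}D_m|\det h|^{1/2}h^{mn}D_n .$$
Here $x+\zeta_j$ and $H_j$ lie in $\mathcal O(R)$. So $tD_t$, $D_\sigma$ and the second term are first order elements of $\mathrm{Diff}^2$. By (2.1),
$$\Box_\zeta-\Delta_x+D_t^2\in\rho^{-1}\mathrm{Diff}^2,\qquad\text{and}\qquad\Delta_x-D_t^2=\Box_0+B_{\zeta_j}.$$
The coefficients of the remainders are smooth expressions in $\zeta$ and its derivatives. Differentiating them along the segment between two displacements replaces one factor of size $t^\nu$ by one of size $t^{\nu+a}$. This gives the second claim. ∎

**Definition 3.2.** A *configuration* is a triple $(q,\zeta,\psi)$ with
$$q_j-p_j\in\mathcal O(t^{\mu+\delta/4}),\qquad\zeta_j\in\mathcal O(t^\nu),\qquad\psi\in\mathcal O(R^2w).$$
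Two configurations *differ at order $a\ge0$* if their differences lie in $\mathcal O(t^{\mu+a})$, $\mathcal O(t^{\nu+a})$ and $\mathcal O(\rho^aR^2w)$ respectively. With $W_j=W_{q_j}(x_j)$, the associated ansatz and error are
$$\phi_A=\sum_j\chi_jW_j+\psi,\qquad\mathcal E=\Box_\zeta\phi_A+\phi_A^5 .$$

We compare $\mathcal E$ with two expressions that act fibre by fibre:
$$\mathcal E_0=\Box_0\phi_A+\sum_j\chi_j\big(W_j^5+5W_j^4\psi+B_{\zeta_j}W_j\big),\qquad\mathcal L(q,\psi)=\Box_0\Big(\psi+\sum_j\chi_j\frac{q_j}{r_j}\Big).$$
The second is linear in $(q,\psi)$ and is used only off the rays.

**Lemma 3.3.** *For every configuration:*

*(a) $\mathcal E-\mathcal E_0\in\mathcal O(\rho^\delta w)$;*

*(b) $\mathcal E_0\in\mathcal O(w)$;*

*(c) $\mathcal E_0-\mathcal L(q,\psi)\in\mathcal O(w\ell/R)$ outside the cores.*

*If two configurations differ at order $a$, the difference of each of these quantities lies in $\rho^a$ times the stated class.*

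*Proof.* We have $W_j\in\mathcal O(\rho^\mu/R)=\mathcal O(\rho^2w)$.

For (a), the remainder in Lemma 3.1 maps $\phi_A$ into $\mathcal O(\rho^\delta w)$, and $B_{\zeta_j}\psi\in\mathcal O(w\ell R/\rho^2)$. Each omitted nonlinear term either contains at least two factors $\psi$ or is supported where $R\asymp\rho$. In both cases it lies in
$$\mathcal O(\rho^{5\mu-4}/R)=\mathcal O(w\ell^2/\rho^2).$$

For (b), use
$$\Box_0(\chi_jW_j)+\chi_jW_j^5=-\chi_j\partial_t^2W_j+[\Box_0,\chi_j]W_j,$$
together with $\Box_0\psi\in\mathcal O(w)$, $W_j^4\psi\in\mathcal O(w\ell^2/R^2)$ and $B_{\zeta_j}W_j\in\mathcal O(w\ell/R)$.

For (c), use the same formulas, $\Delta_x(q_j/r_j)=0$, and the fact that $W_j-q_j/r_j\in\mathcal O(\rho^2w\,\ell^2/R^2)$ outside the cores.

Under a change at order $a$, the functions $W_j$ and $W_j-q_j/r_j$ and the operator $B_{\zeta_j}$ change by $\rho^a$ times their classes. The last assertion follows from the product rule and Lemma 3.1. ∎

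## 4. Preliminaries for model operators

Both model problems are linear and act on each fibre separately. We may therefore localise in $\sigma$ by a partition of unity.

### 4.1 Compact regions

Let $\mathcal S^k$ be the space of smooth functions on $\mathbb R^3$ with $|\partial^\alpha f|\lesssim_\alpha\langle x\rangle^{k-|\alpha|}$. We use the nondegeneracy of the ground state [BE91]: the kernel of $\Delta+5W^4$ in $\dot H^1(\mathbb R^3)$ is spanned by the $\partial_iW$ and $\Lambda W=(\frac12+x\cdot\nabla)W$.

**Lemma 4.1.** *There is a continuous linear map $G$ from $\{f\in\mathcal S^{-3/2}:\int f\,\nabla W=0\}$ to $\mathcal S^{1/2}$ with $(\Delta+5W^4)Gf=f$.*

*Proof.* Work in the usual weighted Hölder spaces, the subscript denoting the growth rate. The map $\Delta:C^{2,1/2}_{1/2}\to C^{0,1/2}_{-3/2}$ is onto, as one sees from the kernel $-\frac1{4\pi}(|x-x'|^{-1}-|x'|^{-1})$. Its null space consists of the constants. Multiplication by $W^4$ is compact between these spaces, so $\Delta+5W^4$ has index one.

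An element $u$ of its kernel satisfies $\Delta u=O(\langle x\rangle^{-7/2})$, so it is a constant plus a decaying function in $\dot H^1$. Its spherical mean is a regular radial solution, hence a multiple of $\Lambda W$. The constant therefore vanishes, and the kernel has dimension four.

The range has codimension three. By Green's formula it is orthogonal to $\nabla W$, so it is exactly the space defined by this condition. Take a bounded right inverse. Interior estimates on dyadic annuli give the higher derivatives. ∎

### 4.2 Self-similar region

Let $r=r_j$ in $\mathcal D_j(4\theta_0)$ and $r=\rho$ elsewhere. We say that $u$ has *type* $(b,\lambda)$ if, off the rays,
$$|\partial_t^k\partial_x^\alpha\partial_\sigma^\gamma u|\lesssim\rho^{b-k}\,r^{-|\alpha|}\,(r/\rho)^\lambda .$$
For functions $\hat p_j(t,\sigma)$ put
$$U[\hat p]=\sum_j\frac{\hat p_j(t_j+r_j,\sigma)}{r_j}.$$
Since $t_j+r_j\asymp\rho$ on $\Gamma$, this is a smooth solution of $\Box_0U=0$ off the rays. At the point $tz_j$ we have $t_k+r_k=e^{d_{jk}}t$ and $r_k=t\sinh d_{jk}$. So if $|\partial_t^k\partial_\sigma^\gamma\hat p_j|\lesssim t^{b-k}$, Taylor's formula shows that
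$$U[\hat p]-\sum_j\chi_j\Big(\frac{\hat p_j(t_j)}{r_j}+\frac{(\mathfrak M\hat p)_j(t_j)}{t_j}\Big)\quad\text{has type }(b-1,1).\tag{4.1}$$

**Lemma 4.2.** *Let $0<a'<a$ and $f\in\mathcal O(\rho^aw)$. There are $\hat p_j\in\mathcal O(t^{\mu+a'})$ and $u\in\mathcal O(\rho^{a'}R^2w)$ with $\mathcal L(\hat p,u)=f$ outside the cores.*

*Proof.* For $c\in\mathbb C^J$ we have $\mathfrak M(ct^s)=t^sM(s,\sigma)c$, where
$$M_{jj}=s,\qquad M_{jk}=e^{sd_{jk}}/\sinh d_{jk}\quad(j\ne k).\tag{4.2}$$
In any vertical strip, $M$ is invertible for large $|\operatorname{Im}s|$, uniformly in $\sigma$. For fixed $\sigma$, $\det M$ thus has finitely many zeros in the strip. After localising to a small patch of $S$, we can choose constants
$$\mu+a'<b'<b<\mu+a,\qquad b\notin\mathbb Z,$$
such that $M$ is invertible on $\operatorname{Re}s=b'$ throughout the patch.

Now $f$ has type $(b-3,-1)$. Cut it off to small $\rho$ and extend it across the lateral boundary of $\Gamma$ by a Seeley extension in the angular variable [See64]. This preserves its type.

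*Step 1: a particular solution.* For $n\ge0$ let
$$f_n(X)=2^{n(b-3)}\big(\chi(\rho)-\chi(2\rho)\big)f(2^{-n}X),\qquad u_n(t,x)=-\frac1{4\pi}\int\frac{f_n(t+|x-x'|,x')}{|x-x'|}\,dx' .$$
Then $u_n$ is the advanced solution of $\Box_0u_n=f_n$, and it does not depend on the Lorentz frame. All bounds below are uniform in $n$.

The contribution of $(1-\sum_j\chi_j)f_n$ to $u_n$ is smooth. Let $v$ be the contribution of $\chi_jf_n$, in the rest frame of $z_j$. The integral formula shows that all $\partial_t^k\partial_\sigma^\gamma v$ are bounded. For each $t$, the right side of
$$\Delta_xv=\partial_t^2v+\chi_jf_n$$
is thus locally bounded in every Lebesgue space of exponent less than $3$, as are its $(t,\sigma)$-derivatives. Hence $\partial_t^k\partial_\sigma^\gamma v$ is $C^\lambda$ in $x$ for every $\lambda<1$. Apply interior elliptic estimates on the balls $B(x,|x|/2)$, inductively in $|\alpha|$ and simultaneously for all $k,\gamma$. On bounded sets this gives
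$$|\partial_t^k\partial_\sigma^\gamma\partial_x^\alpha(v-v|_{x=0})|\lesssim|x|^{\lambda-|\alpha|}.$$
The same elliptic argument shows that $v$ is smooth in $\{\rho<1/2\}$, where $f_n=0$.

Let $k_0=\lceil b-1\rceil\ge0$, and let $T_n$ be the Taylor polynomial of $u_n$ at $X=0$ of degree less than $k_0$. Then $\Box_0T_n=0$. Put
$$u'(X)=\sum_{n\ge0}2^{-n(b-1)}(u_n-T_n)(2^nX).$$
The terms with $2^n\rho\le1/4$ are smooth and of size $2^{-n(b-1)}(2^n\rho)^{k_0}$. Since $\kappa<1$, the support of $u_n$ meets $\Gamma$ in a bounded set. So for large $2^n\rho$ only $T_n$ contributes, with size $2^{-n(b-1)}(2^n\rho)^{k_0-1}$. Both groups sum to $O(\rho^{b-1})$, with all derivatives under $\rho\partial_X$ and $\partial_\sigma$. At each point only boundedly many other terms remain.

Thus $\Box_0u'=f$ in $\Gamma$. With $\bar u_j(t)=u'(tz_j)$, we have $|\partial_t^k\partial_\sigma^\gamma\bar u_j|\lesssim t^{b-1-k}$, and $u'-\sum_j\chi_j\bar u_j(t_j)$ has type $(b-1,\lambda)$ for every $\lambda<1$.

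*Step 2: removing the values on the rays.* Cut $\bar u$ off to small $t$. Then $t^{1-b'}\bar u$ is a Schwartz function of $\log t$. The multiplier $M(b'+i\xi,\sigma)^{-1}$ has bounded derivatives of all orders. The Fourier transform in $\log t$ therefore gives a solution of
$$\mathfrak M\hat p=-t\bar u,\qquad|\partial_t^k\partial_\sigma^\gamma\hat p|\lesssim t^{b'-k}.$$
By (4.1), the function $u''=u'+U[\hat p]-\sum_j\chi_j\hat p_j/r_j$ has type $(b'-1,\lambda)$ for every $\lambda<1$. Also $\mathcal L(\hat p,u'')=f$.

On the support of $\vartheta$ we have $r\asymp R$ and $r/\rho\gtrsim\rho^{\nu-1}$. Taking $\lambda$ close to $1$ gives $(r/\rho)^\lambda\lesssim\rho^{-\epsilon}R/\rho$ there. So $u=\vartheta u''$ lies in the required class. ∎

## 5. Approximate solution

### 5.1 Admissibility

**Lemma 5.1.** *Admissible data exist in the following cases.*

*(a) $J=4$ and $p_j=c_j(\sigma)t^{\mu(\sigma)}$, for any smooth $\nu:S\to(1,\infty)$, provided $S$ has a spacelike unit normal field.*

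*(b) $J=1$ and $p_1=t^\mu$, for any $z_1$ and any integer $\mu\ge1$.*

*(c) $d=3$, $J=2$ and $p_1=p_2=t^2(1+\varepsilon\cos(\xi\log t))$, for some $\xi>0$ and all small $\varepsilon$.*

*Proof.* (a) Projecting the given normal field to $e^\perp$ yields a unit section $e'$ of $e^\perp$. For $0<s<1$ and small $\varepsilon>0$ take
$$z_j=\cosh(\varepsilon a_j)\,e+\sinh(\varepsilon a_j)\,e',\qquad(a_1,\dots,a_4)=(-1,-s,s,1).$$
The matrix $\varepsilon M(\mu)$ from (4.2) extends smoothly to $\varepsilon=0$. It preserves the space of vectors $(c,c',c',c)$. At $\varepsilon=0$ its restriction to this space is
$$\begin{pmatrix}1/2&2/(1-s^2)\\2/(1-s^2)&1/(2s)\end{pmatrix}.$$
The determinant $\frac1{4s}-\frac4{(1-s^2)^2}$ has negative derivative and runs from $+\infty$ to $-\infty$ on $(0,1)$. It therefore has a simple zero.

The values of $\mu$ lie in a compact interval. For one fixed small $\varepsilon$, the implicit function theorem gives a smooth function $s(\mu)$ on this interval at which the determinant of the restriction vanishes. All four entries are positive, so the kernel is spanned by a vector $(1,c'(\mu))$ with $c'$ smooth and negative. Take $\phi_{\rm rad}=0$.

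(b) Take $\phi_{\rm rad}=-\big((t_1+r_1)^\mu-(t_1-r_1)^\mu\big)/(2r_1)$.

(c) Let $D=d_{12}$ and $s=2+i\xi$, where $\xi=(e^{4D}/\sinh^2D-4)^{1/2}$. The number $e^{sD}/(s\sinh D)$ has modulus one, and its argument tends to infinity with $D$. It thus equals $-1$ for some $D$, and then $\mathfrak M(t^s,t^s)=0$. Choose $\phi_{\rm rad}$ linear with $\phi_{\rm rad}(z_1)=\phi_{\rm rad}(z_2)=-2-e^{2D}/\sinh D$. ∎

### 5.2 Modulation

**Lemma 5.2 (Position modulation).** *Let $a\ge0$. Suppose a configuration has error $\mathcal E=f+\mathcal O(\rho^{a+\delta}w)$ with $f\in\mathcal O(\rho^aw\ell/R)$. Then there is a configuration with the same $q$, differing from it at order $a$, whose error lies in $\mathcal O(\rho^{a+\delta/2}w)$. If the bounds on $f$, $q$ and $\zeta$ are sharp, so are the bounds on the changes.*

*Proof.* Work near the $j$-th ray, and extend $R=(|x|^2+t^{2\nu})^{1/2}$ to all $x\in\mathbb R^3$. For every $q$,
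$$\int\partial_iW_q\,\partial_kW_q\,dx=E(W)\delta_{ik}.$$
Differentiating in $t$ and using radial symmetry gives $\int\partial_i\partial_tW_j\,\partial_kW_j\,dx=0$. Moreover $(\dot\zeta_j\cdot\nabla)^2W_j$ is even in $x$. Hence
$$\int(B_{\zeta_j}W_j)\nabla W_j\,dx=E(W)\,\ddot\zeta_j .$$

Since $\int R^{-4}dx\asymp\ell^{-1}$, we have $\int\chi_jf\,\nabla W_j\,dx\in\mathcal O(t^{a+\nu-2})$. The exponent exceeds $-1$. Integrating twice from $t=0$, we find $\zeta_j'$ with $\zeta_j'-\zeta_j\in\mathcal O(t^{\nu+a})$ such that
$$f_j:=\chi_jf+(B_{\zeta_j'}-B_{\zeta_j})W_j\in\mathcal O(t^{a+\mu-2}\ell R^{-2})$$
is orthogonal to $\nabla W_j$.

Apply Lemma 4.1 in the variable $x/q_j^2$, with $(t,\sigma)$ as parameters. This gives
$$(\Delta_x+5W_j^4)u_j=-f_j,\qquad u_j\in\mathcal O\big(t^{a+\mu-2}(\ell R)^{1/2}\big).$$
Set $\psi'=\psi+\sum_j\chi_ju_j$. Since $\ell\lesssim R$, the new configuration differs from the old one at order $a$. By Lemma 3.3(a), its error is, modulo $\mathcal O(\rho^{a+\delta}w)$,
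$$\Big(1-\sum_j\chi_j^2\Big)f+\sum_j\Big(-\chi_j\partial_t^2u_j+[\Box_0,\chi_j]u_j+5(\chi_j^2-\chi_j)W_j^4u_j\Big).$$
The first term is supported where $R\asymp\rho$, so it lies in $\mathcal O(\rho^{a+\delta}w)$. The others lie in
$$\mathcal O\big(\rho^{a+\mu-4}(\ell R)^{1/2}\big)\subset\mathcal O(\rho^{a+\delta/2}w).$$
The construction of $\zeta'$ and $\psi'$ involves no $\sigma$-derivative and no loss in the weights, so it preserves sharp bounds. ∎

**Lemma 5.3 (Scale modulation).** *Suppose a configuration has error $\mathcal E\in\mathcal O(\rho^aw)$ with $a\ge\delta/2$, and let $a'=a-\delta/4$. Then there is a configuration differing from it at order $a'$ whose error lies in $\mathcal O(\rho^{a'}w\ell/R)+\mathcal O(\rho^{a'+\delta}w)$.*

*Proof.* By Lemma 4.2, solve $\mathcal L(\hat p,u)=-\mathcal E$ outside the cores. Pass to $(q+\hat p,\zeta,\psi+u)$, and denote the new quantities by primes. Then
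$$\mathcal E+\mathcal E_0'-\mathcal E_0\in\mathcal O(\rho^{a'}w\ell/R).$$
Outside the cores this follows from Lemma 3.3(c). Inside them it follows from Lemma 3.3(b), because $R\asymp\ell$. By Lemma 3.3(a), this expression differs from $\mathcal E'$ by $\mathcal O(\rho^{a'+\delta}w)$. ∎

### 5.3 Induction

**Proposition 5.4.** *There is a configuration with $\mathcal E\in\mathcal O(\rho^k)$ for every $k$, for which the bounds $\zeta_j\in\mathcal O(t^\nu)$ and $\psi\in\mathcal O(R^2w)$ are sharp.*

*Proof.* Start with $q=p$, $\zeta=0$ and
$$\psi=\vartheta\Big(\phi_{\rm rad}+U[p]-\sum_j\chi_j\frac{p_j}{r_j}\Big).$$
By admissibility and the Taylor expansion behind (4.1), the bracket vanishes on the rays and $\psi\in\mathcal O(R^2w)$. Also $\mathcal L(p,\psi)=0$ outside the cores. Lemma 3.3 gives $\mathcal E_0\in\mathcal O(w\ell/R)$. These two bounds are sharp, since $\psi$ and $\mathcal E_0$ are computed fibrewise from $p$ and $\phi_{\rm rad}$.

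Lemma 5.2, with $a=0$ and $f=\mathcal E_0$, gives a configuration with sharp bounds and error in $\mathcal O(\rho^{\delta/2}w)$. From then on, Lemma 5.3 followed by Lemma 5.2 improves an error $\mathcal O(\rho^aw)$ to $\mathcal O(\rho^{a+\delta/4}w)$, by a change at order $a-\delta/4$.

Sum these changes asymptotically. That is, multiply the $n$-th by $\chi(\rho/\epsilon_n)$, or by $\chi(t/\epsilon_n)$ for $q$ and $\zeta$, with $\epsilon_n\downarrow0$ sufficiently fast. The result differs from the $n$-th iterate at an order tending to infinity. By Lemma 3.3(a) and (b), its error vanishes to infinite order. All the summed changes have positive order, so the bounds remain sharp. ∎

## 6. Linear estimate

### 6.1 Time functions

Fix $\kappa<\kappa_1<\kappa_2<1$ and apply Proposition 5.4 on $\Gamma_{\kappa_2}$. We identify a neighbourhood of $S$ with a neighbourhood of the zero section through $\Phi_\zeta$, so that $\Box=\Box_\zeta$. Put
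$$V=5\phi_A^4,\qquad V_0=5\sum_j\chi_jW_j^4 .$$
The sharp bound on $\psi$ gives $|W_j^3\psi|\lesssim\ell^2/(R^2\rho^2)$. Hence
$$|V-V_0|\lesssim\rho^{-2},\qquad 0\le V_0\lesssim R^{-2}.\tag{6.1}$$

For a small $c_0>0$ and $i=1,2$, let $\tau_i=t_e+\kappa_i(r_e^2+c_0t_e^2)^{1/2}$. On each fibre these functions have timelike differentials and increase to the future. Moreover $\tau_1\asymp\rho$ on $\Gamma_\kappa$. The set $\{\tau_1\ge0\}\setminus0$ is contained in $\Gamma_{\kappa_2}$, and $\tau_2\asymp\rho$ on it.

Inside the future cone, let $\tau$ be a regularised maximum of $\sqrt{-\eta(X,X)}$ and $c_1\tau_1$. We take the regularisation homogeneous of degree one, nondecreasing in both arguments, and equal to the maximum when their ratio lies outside $[1/2,2]$. Outside the future cone let $\tau=c_1\tau_1$. Then $\tau$ is smooth off the zero section, with fibrewise timelike differential. For small $c_1$,
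$$\tau^2=t_j^2-r_j^2\qquad\text{in }\mathcal D_j(4\theta_0).$$
By (2.2), $d\tau$ and $d\tau_2$ are uniformly timelike for $g$ near $S$. We work in the bounded Lipschitz domain
$$\Omega=\{\tau>0,\ \tau_2<\epsilon_0\},\qquad\text{where }\tau\lesssim\rho\lesssim\epsilon_0 .$$
Integrals and the $L^2$ norm $\|\cdot\|$ are taken over $\Omega$ with the Minkowski volume form.

### 6.2 Carleman estimate

Consider weights
$$\Theta(\tau)=\exp\int_\tau^1N(s)\frac{ds}s,\qquad N\ge N_0,\qquad|(\tau\partial_\tau)^iN|\le1\quad(i=1,2).\tag{6.2}$$

**Proposition 6.1.** *There are $\epsilon_0,N_0,C$ such that, for every weight (6.2) and every $u\in C_c^\infty(\Omega)$,*
$$\|\Theta^{-1}u\|\le C\|\Theta^{-1}(\Box+V)u\| .$$

*Proof.* Let $\theta<\theta_0/2$ be a small parameter. Constants $c,C$ are independent of $\theta$, while $C_\theta$ may depend on it. None depends on $N$. We take $\epsilon_0$ small depending on $\theta$. The symbol $|\partial v|$ denotes the size of the coordinate gradient.

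Set
$$T=-\tau\nabla\tau,\qquad\Xi=-\tau^{-2}g^{-1}(d\tau,d\tau)\asymp\tau^{-2},\qquad v=\Theta^{-1}u,\qquad F=\Theta^{-1}(\Box+V)u .$$
Since $\nabla\log\Theta=N\tau^{-2}T$, (6.1) gives
$$F=\Box v+(V_0-N^2\Xi)v+2N\tau^{-2}Tv+O(N\tau^{-2})v .\tag{6.3}$$

*Step 1: the multiplier.* Let $T_0$ be defined like $T$, but with the fibre metric. In $\mathcal D_j(4\theta_0)$ it equals $t\partial_t+x\cdot\nabla_x$. Let $\chi_j^\theta=\chi(r_j/(\theta t_j))$, extended by zero to $t_j\le0$, and let $\beta_j=2t\dot q_j/q_j$. By admissibility, $\beta_j\ge1+c$, and $\beta_j$ is bounded with all derivatives under $t\partial_t$ and $\partial_\sigma$. Define
$$Y=T_0+\sum_j\chi_j^\theta(\beta_j-1)\,x_j\cdot\nabla_{x_j},\qquad\beta=\sum_j\chi_j\beta_j+\Big(1-\sum_j\chi_j\Big)\beta_*,$$
where $\beta_*\ge2$ is a large constant independent of $\theta$. Define also a weight $\omega>0$ by
$$\omega^2=\sum_j\chi_j^\theta\,\frac{R^2}{t_j^2}+\Big(1-\sum_j\chi_j^\theta\Big)\theta^2 .$$
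Thus $\omega\le3\theta$ everywhere, $\omega\asymp R/t$ in $\mathcal D_j(2\theta)$, and $\omega\ge\theta$ outside $\bigcup_j\mathcal D_j(\theta)$.

Let $Q=\frac12\mathrm{Lie}_Yg^{-1}+\beta g^{-1}$. We claim that
$$|(Y-T)v|\le C\tau\omega|\partial v|,\tag{6.4}$$
$$\beta\,\Xi+\tfrac12Y\Xi\ge c\,\tau^{-2},\tag{6.5}$$
$$|\beta V_0+\tfrac12YV_0|\le C_\theta\tau^{-2},\tag{6.6}$$
$$Q(dv,dv)\ge-C_\theta\big(\tau^{-2}|Tv|^2+\omega^2|\partial v|^2\big).\tag{6.7}$$

For (6.4), work first in $\mathcal D_j(2\theta)$. There $T=-g^{-1}(t\,dt-x\cdot dx)$. By (2.1), (2.3) and the sharp bound $|\dot\zeta_j|\lesssim\ell/t$, we have $T=t\partial_t+O(R)\partial$. The same is true of $Y$. Elsewhere $Y=T_0$, $\omega=\theta$, and $T-T_0=O(\rho^{\delta/2})\tau\partial$.

For (6.5), on the support of $\chi_j$ we have $Y\tau\le\tau$, because $\beta_j>1$. Also $\tau^2\Xi=1+O(\rho^{\delta/2})$ and $Y(\tau^2\Xi)=O(\rho^{\delta/2})$. So the left side is at least $(\beta-1-C\rho^{\delta/2})\tau^{-2}$. Off these supports $|Y\Xi|\le C\Xi$, and it suffices to take $\beta_*$ large.

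Outside $\bigcup_j\mathcal D_j(\theta)$, both (6.6) and (6.7) are immediate, since $R\ge c\theta\rho$, $\omega\ge\theta$ and $|Q|\le C_\theta$ there. In $\mathcal D_j(\theta)$ we have $Y=t\partial_t+\beta x\cdot\nabla_x$ with $\beta=\beta_j$. Thus $Y(x/q_j^2)=0$ and $YV_0=-2\beta V_0$, which proves (6.6).

It remains to prove (6.7) in $\mathcal D_j(\theta)$, using (2.3). Since $[Y,\partial_{x^i}]=-\beta\partial_{x^i}$, the transversal part $\sum_i\partial_{x^i}\otimes\partial_{x^i}$ contributes exactly zero to $Q$. By Proposition 5.4, $|b_m|+|Yb_m|\le C\omega$. Therefore
$$D_m=\partial_m+O(\omega)\nabla_x,\qquad[Y,D_t]=-\partial_t+O(\omega)\nabla_x,\qquad[Y,D_\sigma]=O(\omega)\nabla_x .$$
Also $(h^{mn})=\operatorname{diag}(-1,h_S^{-1})+O(t)$ and $Yh^{mn}=O(t)$. It follows that
$$\begin{aligned}Q(dv,dv)={}&(1-\beta)|\partial_tv|^2+\beta|\partial_\sigma v|_{h_S}^2+O(t)\big(|\partial_tv|^2+|\partial_\sigma v|^2\big)\\&+O\big(\omega|\nabla_xv|\,(|\partial_tv|+|\partial_\sigma v|+\omega|\nabla_xv|)\big).\end{aligned}$$
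The positive term $\beta|\partial_\sigma v|_{h_S}^2$ absorbs every other occurrence of $\partial_\sigma v$. Since $|\partial_tv|\le C(\tau^{-1}|Tv|+\omega|\partial v|)$, we obtain (6.7).

*Step 2: the weighted gradient.* Put
$$I_0^2=\int N^2\tau^{-2}v^2,\qquad I_1^2=\int N\tau^{-2}|Tv|^2,\qquad I_2^2=\int N\omega^2|\partial v|^2,\qquad I^2=I_0^2+I_1^2+I_2^2 .$$
Multiply (6.3) by $N\omega^2v$, integrate by parts, and drop the term containing $-N^2\Xi$. This gives
$$\int N\omega^2g^{-1}(dv,dv)\le\int\Big(\tfrac12\Box(N\omega^2)+N\omega^2V_0-\operatorname{div}(N^2\omega^2\tau^{-2}T)+CN^2\omega^2\tau^{-2}\Big)v^2+CI_0\|\tau F\| .$$
By (6.1), $\omega^2V_0\le C\tau^{-2}$. Also $|\Box(N\omega^2)|\le C_\theta N\tau^{-2}$. The formula $T=t\partial_t+O(R)\partial$ in $\mathcal D_j(2\theta)$ gives $|T\omega^2|\le C\theta^2$, so the divergence is bounded by $C\theta^2N^2\tau^{-2}$.

Since $T/\tau$ is uniformly timelike, $|\partial v|^2\le C\big(g^{-1}(dv,dv)+C\tau^{-2}|Tv|^2\big)$. We conclude that
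$$I_2^2\le C\theta^2(I_0^2+I_1^2)+C_\theta N_0^{-1}I_0^2+CI_0\|\tau F\| .\tag{6.8}$$

*Step 3: the main identity.* Let $\gamma_0=\frac12\operatorname{div}Y-\beta$. By (2.2), $|\gamma_0|+\tau^2|\Box\gamma_0|\le C_\theta$. For any smooth $Z$, integration by parts gives
$$\int(\Box v+Zv)(Yv+\gamma_0v)=\int Q(dv,dv)+\Big(\tfrac12\Box\gamma_0-\beta Z-\tfrac12YZ\Big)v^2 .$$
Take $Z=V_0-N^2\Xi$. By (6.5)–(6.7) and $|YN|\le C$, the right side is at least $cI_0^2-C_\theta N_0^{-1}I^2$. By (6.4),
$$\int2N\tau^{-2}\,Tv\,Yv\ge2I_1^2-CI_1I_2\ge I_1^2-CI_2^2 .$$
The other terms in the product of (6.3) with $Yv+\gamma_0v$ integrate to at most $C_\theta N_0^{-1/2}I^2$ in absolute value. Finally, $|\int F(Yv+\gamma_0v)|\le C_\theta I\|\tau F\|$. Thus
$$cI_0^2+I_1^2\le CI_2^2+C_\theta N_0^{-1/2}I^2+C_\theta I\|\tau F\| .$$
Combining this with (6.8), we get
$$I^2\le\big(C\theta^2+C_\theta N_0^{-1/2}\big)I^2+C_\theta I\|\tau F\| .$$
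Fix $\theta$ small and then $N_0$ large. Then $\|v\|\le I\le C_\theta\|\tau F\|\le C_\theta\|F\|$. ∎

### 6.3 A right inverse

From now on, $\partial^\alpha$ denotes derivatives in Minkowski coordinates. Let $\mathcal F^s$ be the space of functions on $\Omega$ with $\tau^{-k}\partial^\alpha v\in L^2$ for all $k$ and all $|\alpha|\le s$.

**Lemma 6.2.** *Let $\epsilon_0$ be small. If $v$ and $\Box v$ belong to $\mathcal F^0$, then*
$$\|\varpi(\tau)\,\partial v\|\le C\|\varpi(\tau)\,\Box v\|$$
*for every continuous nonincreasing $\varpi>0$. In particular $v\in\mathcal F^1$.*

*Proof.* Since $S$ is compact, spacelike and acausal, there is $c<1$ with $|y^0-y'^0|\le c|\bar y-\bar y'|$ for $y,y'\in S$. Causally related points of $\overline\Omega$ are therefore at distance $O(\epsilon_0)$. The segment between them stays near $S$, so both $\tau$ and $\tau_2$ increase along it to the future.

Extend $v$ and $f=\Box v$ by zero. With $\chi^{(n)}=1-\chi(n\tau)$, the commutator
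$$[\Box,\chi^{(n)}]v=2\operatorname{div}(v\nabla\chi^{(n)})-v\,\Box\chi^{(n)}$$
tends to zero in distributions, because $\tau^{-2}v\in L^2$. So $\Box v-f$ is supported in $\overline\Omega\cap\{\tau_2=\epsilon_0\}$, whose future does not meet $\Omega$.

Hence $v$ agrees on $\Omega$ with the retarded solution with source $f$. On $\{\tau<a\}$, only the part of $f$ in $\{\tau<a\}$ contributes. The standard energy inequality gives
$$\int_{\tau<a}|\partial v|^2\le C\int_{\tau<a}|f|^2 .$$
Set $\varpi=0$ for arguments larger than $1$, and integrate this against $-d(\varpi^2)(a)$. ∎

For a weight (6.2) with $N(\tau)\to\infty$ as $\tau\to0$, write
$$\|v\|_{s,k}=\sum_{|\alpha|\le s}\|\tau^k\Theta\,\partial^\alpha v\| .$$
Such a $\Theta$ grows faster than every power of $1/\tau$, so finiteness of this norm implies $v\in\mathcal F^s$.

**Theorem 6.3.** *For each such weight there is a linear operator $\mathfrak S$ with $(\Box+V)\mathfrak Sf=f$ in $\Omega$. For every $s$ there is $k_s$ such that $\|\mathfrak Sf\|_{s,k_s}\le C_s\|f\|_{s,0}$.*

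*Proof.* By Proposition 6.1, the functional
$$\Theta^{-1}(\Box+V)u\mapsto\int fu,\qquad u\in C_c^\infty(\Omega),$$
is well defined and has norm at most $C\|\Theta f\|$ on a subspace of $L^2$. Let $\Theta v$ be its Riesz representative in the closure of that subspace, and put $\mathfrak Sf=v$. Then $(\Box+V)v=f$, and the estimate holds for $s=0$ with $k_0=0$.

Every derivative of $V$ is bounded by a power of $1/\tau$. Every $\tau^k\Theta$ is comparable on $\Omega$ to a nonincreasing function of $\tau$. Applying Lemma 6.2 to $\Box\partial^\alpha v=\partial^\alpha(f-Vv)$ for $|\alpha|=s$ gives the step from $s$ to $s+1$. ∎

## 7. Nonlinear solutions

*Proof of Theorem 1.5.* Fix $s=d+3$. Let $\chi_0=1-\chi(C\tau/\rho)$, with $C$ so large that $\chi_0=1$ on $\Gamma_\kappa$, and let $f=\chi_0P[\phi_A]$. On the support of $f$ we have $\tau\asymp\rho$. By Proposition 5.4, $f$ vanishes to infinite order at $\tau=0$ with all its derivatives.

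Choose a rapidly decreasing sequence $a_n\downarrow0$ such that $|\partial^\alpha f|\le\tau^{s+N_0+n}$ whenever $\tau\le a_n$ and $|\alpha|\le s$. Let $N=N_0$ for $\tau\ge a_1$, and let $N$ increase slowly from $N_0+n-1$ to $N_0+n$ as $\tau$ decreases from $a_n$ to $a_{n+1}$. Then (6.2) holds, $N\to\infty$, and $\tau^{-s}\Theta\,\partial^\alpha f$ is bounded for $|\alpha|\le s$. Consequently
$$f_\epsilon=\chi(\rho/\epsilon)f\qquad\text{satisfies}\qquad\|f_\epsilon\|_{s,0}\to0\quad\text{as }\epsilon\to0 .$$

Let $\mathcal X$ be the Banach space with norm $\|\cdot\|_{s,k_s}$, and let
$$\mathcal N[v]=(\phi_A+v)^5-\phi_A^5-5\phi_A^4v .$$
By Sobolev embedding, $|\partial^\alpha v|\le C_k\tau^k\|v\|_{\mathcal X}$ for every $k$ and all $|\alpha|\le s/2$. The derivatives of $\phi_A$ are bounded by powers of $1/\tau$. Each term of $\mathcal N[v]$ has at least two factors $v$, and at most one of them receives more than $s/2$ derivatives. So on the unit ball of $\mathcal X$,
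$$\|\mathcal N[v]-\mathcal N[v']\|_{s,0}\le C\big(\|v\|_{\mathcal X}+\|v'\|_{\mathcal X}\big)\|v-v'\|_{\mathcal X}.$$
For small $\epsilon$, the map $v\mapsto-\mathfrak S(f_\epsilon+\mathcal N[v])$ is a contraction on a small ball of $\mathcal X$. Its fixed point satisfies
$$P[\phi_A+v]=P[\phi_A]-f_\epsilon,$$
and the right side vanishes on $\Gamma_\kappa\cap\{\rho<\epsilon\}$.

If $v\in\mathcal F^{s'}$ with $s'\ge s$, the same product estimates give $\Box v\in\mathcal F^{s'}$. Lemma 6.2 then gives $v\in\mathcal F^{s'+1}$. Hence $v$ is smooth and vanishes to infinite order at $S$.

The map $\Phi_\zeta$ is a bijection near $S$ and agrees with $\sigma+X$ outside $\Gamma_\kappa$. So $\phi=\phi_A+v$ solves (1.1) on a set of the form stated in the theorem. In $\mathcal D_j(\theta_0)$ the Fermi coordinate is $x_j+\zeta_j$. The asserted estimates now follow from Proposition 5.4. ∎

*Proof of Corollary 1.2.* Choose a smooth $\mathfrak h\ge0$ on $S_0$ with zero set $K$, so small in $C^1$ that
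$$S=\{(-\mathfrak h(\sigma),\sigma):\sigma\in S_0\}$$
is spacelike and acausal. Apply Theorem 1.5 with $J=1$, $z_1=e$ and $p_1=t$. The next three paragraphs apply to any admissible data on this $S$.

If $\sigma+X$ has $y^0\ge0$, then $X^0\ge0$, so $X\in\Gamma_\kappa$ unless $X=0$. For some $a>0$, the solution is therefore smooth on $[0,a]\times\{\operatorname{dist}(\bar y,K)\le5a\}$ with $\{0\}\times K$ removed. Multiply its Cauchy data at $y^0=0$ by a cutoff that equals $1$ for $a\le\operatorname{dist}\le3a$ and is supported in $a/2<\operatorname{dist}<4a$. These smooth data have a smooth, compactly supported evolution $\phi'$ up to some time $s_0<a/2$. By finite speed of propagation, $\phi'=\phi$ near $\{\operatorname{dist}=2a\}$. Use $\phi$ inside this set and $\phi'$ outside.

We have $|\phi|\lesssim\rho^\mu/R$ and $|\partial\phi|\lesssim\rho^\mu/R^2$. On the slice $y^0=s$ we have $\rho\gtrsim s+\mathfrak h(\sigma)$, and the two are comparable in $\mathcal D_j(4\theta_0)$. There the slice is a graph over $(x_j,\sigma)$, and $\int\rho^{2\mu}R^{-4}dx_j\lesssim1$. Elsewhere $|\partial\phi|^2\lesssim\rho^{2\mu-4}$, which is uniformly integrable in $x_e\in\mathbb R^3$ because $2\mu>1$. So the solution is bounded in $\dot H^1\times L^2$.

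On the rays $|\phi|\asymp\rho^{-\mu}$. Hence $\phi$ is unbounded near each point of $\{0\}\times K$, and
$$\|\phi(s)\|_{L^\infty}\asymp\sup_{\sigma\in S_0}\,(s+\mathfrak h(\sigma))^{-\mu(\sigma)}\qquad\text{as }s\downarrow0 .\tag{7.1}$$

Finally let $K=S_0$, so that $\mathfrak h=0$, $z_1=\partial_{y^0}$ and $\mu=1$. By the bounds above, the region $\{R\ge C_1\ell,\ \rho\le\epsilon\}$ of the slice carries energy $O(C_1^{-1}+\epsilon)$. In $\{R\le C_1\ell\}$, after rescaling $x$ by $q_1^2$, the solution and its transversal gradient converge to those of $W$, while the $t$- and $\sigma$-derivatives are negligible. This region thus carries energy $E(W)+O(C_1^{-1})+o(1)$ per unit volume of $S_0$. Let $s\to0$, and then $C_1\to\infty$ and $\epsilon\to0$. ∎

*Proof of Corollary 1.3.* Put $b_n=(L(n)+1)/n$. Then $b_n\downarrow0$ and $b_n-b_{n+1}\ge1/(n(n+1))$. Interpolating by rescaled smooth steps, choose a nondecreasing function $\mathfrak g$ on $[0,b_1]$ with $\mathfrak g(b_n)=\varepsilon e^{-n}$ and $\mathfrak g(0)=0$. Its $k$-th derivative is $O(n^{2k}e^{-n})$ on $[b_{n+1},b_n]$, so it is smooth.

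Let $S_0$ be a round sphere in $\mathbb R^{d-2}\times\{0\}$, and let $b:S_0\to[0,b_1]$ be smooth and onto. Take $\mathfrak h=\mathfrak g\circ b$, with $\varepsilon$ small, and $\mu=\alpha+b$. The vector $\partial_{y^d}$ is a spacelike unit normal to the graph $S$. So Lemma 5.1(a) and the previous proof apply.

Evaluate (7.1) at $s\asymp e^{-n}$. The points with $b\le b_n$ contribute at most $Ce^{n\alpha+L(n)}$, and this size is attained where $b=b_n$. For $k<n$, the points with $b_{k+1}\le b\le b_k$ contribute at most $Ce^{k\alpha+L(k)}$. Since $L(n+1)-L(n)\le L(n)/n$ is bounded, the claim follows. ∎

## References

[BE91] G. Bianchi, H. Egnell, *A note on the Sobolev inequality*, J. Funct. Anal. 100 (1991).

[CHS26] X. Chen, J. Holmer, S. Shen, *Conformal oscillation, a global Kelvin tower, and concentric Type II blow-up for the three-dimensional quintic wave equation*, arXiv:2611.41699.

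[CMZ18] T. Cazenave, Y. Martel, L. Zhao, *Solutions blowing up on any given compact set for the energy subcritical wave equation*, arXiv:1812.03949.

[CMZ19] T. Cazenave, Y. Martel, L. Zhao, *Solutions with prescribed local blow-up surface for the nonlinear wave equation*, arXiv:1904.03893.

[Col18] C. Collot, *Type II blow up manifolds for the energy supercritical semilinear wave equation*, Mem. Amer. Math. Soc. 252 (2018).

[Colb26] M. J. Colbrook, *Harmonic spheres and singularities of critical wave maps*, arXiv:2612.25611.

[DHKS14] R. Donninger, M. Huang, J. Krieger, W. Schlag, *Exotic blowup solutions for the $u^5$ focusing wave equation in $\mathbb R^3$*, Michigan Math. J. 63 (2014).

[DJM18] M. del Pino, R. Jerrard, M. Musso, *Interface dynamics in semilinear wave equations*, arXiv:1808.02471.

[DMP10] M. del Pino, M. Musso, F. Pacard, *Bubbling along boundary geodesics near the second critical exponent*, J. Eur. Math. Soc. 12 (2010).

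[DMW17] M. del Pino, M. Musso, J. Wei, *Geometry driven Type II higher dimensional blow-up for the critical heat equation*, arXiv:1710.11461.

[DMWZ26] M. del Pino, M. Musso, J. Wei, Y. Zhou, *Collapsing-tube type II blow-up for the energy-supercritical heat equation*, arXiv:2607.16733.

[Hör63] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.

[HR12] M. Hillairet, P. Raphaël, *Smooth type II blow-up solutions to the four-dimensional energy-critical wave equation*, Anal. PDE 5 (2012).

[Jen17] J. Jendrej, *Construction of type II blow-up solutions for the energy-critical wave equation in dimension 5*, J. Funct. Anal. 272 (2017).

[Jer09] R. Jerrard, *Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space*, arXiv:0909.3548.

[Kad26] I. Kadar, *Smooth finite time singularity formation without quantization*, arXiv:2603.14985.

[KL26] I. Kadar, W. Li, *Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations*, arXiv:2602.02715.

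[KL93] S. Kichenassamy, W. Littman, *Blow-up surfaces for nonlinear wave equations, I*, Comm. Partial Differential Equations 18 (1993).

[KS14] J. Krieger, W. Schlag, *Full range of blow up exponents for the quintic wave equation in three dimensions*, J. Math. Pures Appl. 101 (2014).

[KST09] J. Krieger, W. Schlag, D. Tataru, *Slow blow-up solutions for the $H^1(\mathbb R^3)$ critical focusing semilinear wave equation*, Duke Math. J. 147 (2009).

[RS11] P. Raphaël, J. Szeftel, *Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS*, J. Amer. Math. Soc. 24 (2011).

[See64] R. T. Seeley, *Extension of $C^\infty$ functions defined in a half space*, Proc. Amer. Math. Soc. 15 (1964).

[4D26] *Type II blowup with collapsing solitons in nonradial interaction for 4D energy-critical wave equation*, arXiv:2612.37563.
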